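\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

\title{Compactness of genus-$g$ helicoids of fixed pitch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete embedded minimal surface in $\R^3$ with genus $g$ and one end has curvature bounded in terms of $g$ and the pitch of its asymptotic helicoid. Every sequence of such surfaces asymptotic to one helicoid has a sub-sequence that splits along the axis into at most $g$ surfaces, asymptotic to that same helicoid, whose genera add up to $g$. If there is more than one, they obey a balancing condition. This sharpens a compactness theorem of Bernstein and Breiner for complete surfaces. We also show that their theorem fails for surfaces with boundary.
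\end{abstract}
\maketitle

\section{Introduction}

We study where the handles of a genus-$g$ helicoid can lie and how large they can be. Let $\cE(1,g)$ be the set of complete, connected, properly embedded minimal surfaces in $\R^3$ with genus $g$ and one end. Write $\R^3=\C\times\R$, with coordinates $(w,x_3)$, and put
\[
H=\{(se^{it},t):s,t\in\R\},\qquad \sigma_t(w,x_3)=(e^{it}w,x_3+t).
\]
For $g\ge1$, each element of $\cE(1,g)$ is the image under a similarity of a surface asymptotic to $H$ \cite{BB2,MP}. The ratio of the similarity is its \emph{pitch}. We denote by $\cH(g)$ the set of elements of $\cE(1,g)$ asymptotic to $H$, and put $\cH(0)=\{H\}$.

Theorem 1.1 of Bernstein and Breiner \cite{BBg} concerns surfaces through the origin that satisfy
\begin{equation}\label{inj}
\inj(0)\le\Delta,\qquad \inj\ge\epsilon>0\ \text{ on }\mathcal B_\Delta(0).
\end{equation}
It asserts that a sequence of such surfaces in $\cE(1,g)$ sub-converges to an element of $\cE(1,k)$ for some $1\le k\le g$. It does not relate the scale selected by \eqref{inj} to the pitch, and it follows only one group of handles. At fixed pitch, compactness has been studied for $g=1$, in \cite{HW1} for surfaces containing two lines and in \cite{BB1} in general. The latter paper leaves open whether, for $g\ge2$, the scales of the genus are related to the pitch at all. Our main result shows that they are. It has no hypothesis on the injectivity radius, and it accounts for all of the genus.

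\begin{thm}\label{main}
For each $g\ge1$ there is a constant $C(g)$ so that $|A|\le C(g)$ on every $\Sigma\in\cH(g)$. Moreover, every sequence $\Sigma_n\in\cH(g)$ has a sub-sequence for which there are $1\le l\le g$ and heights $t_n^1<\dots<t_n^l$, with $t_n^{j+1}-t_n^j\to\infty$, so that:
\begin{enumerate}
\item For each $j$, the surfaces $\sigma_{-t_n^j}(\Sigma_n)$ converge to a surface $\Sigma^j\in\cH(g_j)$ with $g_j\ge1$.
\item $g_1+\dots+g_l=g$.
\item If $|s_n-t_n^j|\to\infty$ for all $j$, then $\sigma_{-s_n}(\Sigma_n)$ converges to $H$.
\item There is a $C$ so that, for all $n$ and all $p\in\Sigma_n$,
\[
\dist(p,H)\le C\big/\log\big(2+\min_j|p-(0,0,t_n^j)|\big).
\]
\end{enumerate}
\end{thm}

Convergence of complete surfaces always means smooth convergence with multiplicity one on compact subsets of $\R^3$.

\begin{cor}\label{cpt}
The set $\cH(0)\cup\dots\cup\cH(g)$ is sequentially compact. If $\Sigma_n\in\cE(1,g)$ satisfy \eqref{inj}, then their pitches stay in a compact subset of $(0,\infty)$, and a sub-sequence converges to an element of $\cE(1,k)$ for some $1\le k\le g$.
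\end{cor}

One would like to know that always $l=1$, that is, that $\cH(g)$ is compact modulo screw motions. We do not prove this. We do show that it can fail only if an explicit equation holds. To each $\Sigma\in\cH(g)$ we attach a complex number $\mu(\Sigma)$, its \emph{moment}. This is the first coefficient in which the Weierstrass data of its end can differ from those of $H$; see \eqref{end}.

\begin{thm}\label{balance}
In Theorem \ref{main}, put $\mu^j=\mu(\Sigma^j)$. Then $\mu(\Sigma_n)\to\mu^1+\dots+\mu^l$. If $l\ge2$ and $\delta_n^j=\min_{k\ne j}|t_n^j-t_n^k|$, then for each $j$
\[
\lim_{n\to\infty}\ \sum_{k\ne j}\re(\mu^j\mu^k)\Big(\frac{\delta_n^j}{t_n^j-t_n^k}\Big)^3=0 .
\]
\end{thm}

\begin{cor}\label{noloss}
One has $l=1$ in each of the following cases:
\begin{enumerate}
\item The conformal compactifications of the $\Sigma_n$ stay in a compact subset of the moduli space of genus-$g$ curves.
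\item Each $\Sigma_n$ is invariant under a half-turn about a horizontal line, and the quotient is a disk.
\item $g=2$ and each $\Sigma_n$ contains the $x_3$-axis.
\item $\re\mu>|\im\mu|$ on $\cH(k)$ for all $1\le k<g$.
\end{enumerate}
\end{cor}

The examples of Hoffman, Traizet and White \cite{HTW} have the symmetry in (2). We do not know whether the inequality in (4) holds. Even $\cH(1)$ has been classified only under the assumption that the surface contains two orthogonal lines \cite{JLXY}.

The theorem of \cite{BBg} is stated more generally for the class $\cE(1,g,R)$ of connected embedded genus-$g$ minimal surfaces with connected boundary in $\partial B_R(0)$. There one also assumes $R_n/r_+(\Sigma_n)\to\infty$, where $r_+(\Sigma)$ is the infimum of the radii of balls in $B_R(0)$ in which $\Sigma$ has a component of genus $g$. In this generality the statement is false, so completeness is essential in Corollary \ref{cpt}.

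\begin{thm}\label{example}
There are $\Sigma_n\in\cE(1,1,R_n)$, satisfying \eqref{inj} with fixed $\epsilon$ and $\Delta$ and having $R_n/r_+(\Sigma_n)\to\infty$, whose intrinsic balls about $0$ converge smoothly to a catenoid. In particular, no sub-sequence converges to an element of $\cE(1,1)$.
\end{thm}

\begin{rem}
On the scale of their genus, these surfaces spiral like a helicoid along a line and also have a catenoidal neck at a point off that line. The proofs in \cite{BB1,BBg} exclude this behavior by applying the no-mixing theorem of Colding and Minicozzi \cite{CM5} in positive genus. For that reason we use none of the compactness results of \cite{BB1,BBg}. The example has no bearing on the no-mixing theorem for planar domains.
\end{rem}

Most of the work is in Section \ref{position}. In place of lamination theory we use the fact that the Weierstrass data are meromorphic forms of bounded degree. Embeddedness restricts their limits, in the spirit of Hauswirth, P\'erez and Romon \cite{HPR}. Necks far from the axis are then excluded by a balancing argument. The idea of balancing necks in a weak limit is due to Traizet \cite{T1}, and it was used on the helicoid, for symmetric surfaces in $\mathbb S^2\times\R$, in \cite{HTW}. The example of Theorem \ref{example} is made by opening a node, as in \cite{T2}.

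We write $B_r(x)$ and $\mathcal B_r(x)$ for extrinsic and intrinsic balls, $D_r(a)$ for disks in $\C$, and $A$ for the second fundamental form. We pass to sub-sequences without comment. Constants $C$ may depend on the sequence, but not on $n$.

\section{Position of the Genus}\label{position}

In this section we show that the handles of a sequence $\Sigma_n\in\cH(g)$, $g\ge1$, lie in finitely many pieces of bounded size near the axis. We first show that, in the coordinate given by the logarithm of the Gauss map, $\Sigma_n$ is a plane with finitely many holes of bounded size. We then show that the holes far from the axis shrink to points, and finally that there are no such holes.

\subsection{Weierstrass data}
Let $dh=dx_3+i\,dx_3^*$, and let $G$ be $-i$ times the stereographic projection of the Gauss map. Write
\[
G=e^{i\ph},\qquad \ph=\theta+iy,\qquad \psi=dh/d\ph,\qquad E=\psi-1 .
\]
The function $y$ and the form $d\ph$ are single valued. The Weierstrass representation reads
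\begin{equation}\label{W}
2\,dw=i\big(\overline{G^{-1}dh}-G\,dh\big),\qquad dx_3=\re dh .
\end{equation}
The metric is $\cosh y\,|dh|$, and $|A|^2=2|\psi|^{-2}\cosh^{-4}y$. The helicoid $H$ has $dh=d\ph$ and is parametrized by $(e^{i\theta}\sinh y,\theta)$. In general, $\xi=w-e^{i\theta}\sinh y$ satisfies
\begin{equation}\label{xi}
2\,d\xi=i\big(\overline{G^{-1}E\,d\ph}-GE\,d\ph\big).
\end{equation}

We use the description of the end from \cite{BB2,MP}.

\begin{thm}\label{endthm}
Each $\Sigma\in\cH(g)$ is conformally a compact Riemann surface minus a point $\infty$. For one orientation of $\Sigma$, a branch of $\ph$ maps a punctured neighborhood of $\infty$ conformally onto the exterior of a disk, and there
\begin{equation}\label{end}
\psi=1+\mu\ph^{-2}+O(\ph^{-3}),\qquad x_3-\theta\to0,
\end{equation}
and $\xi\to0$ along horizontal lines. Conversely, such an end is asymptotic to $H$.
\end{thm}

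The number $\mu=\mu(\Sigma)$ is the moment. The form $dh$ has $2g$ zeros, which are the zeros and poles of $G$. The form $d\ph$ has at most $4g$ zeros, so $\psi$ has degree at most $4g$. The half-turn about the axis replaces $(w,\ph,dh)$ by $(-w,\bar\ph,\overline{dh})$. By this symmetry, statements about $y>0$ have counterparts for $y<0$.

Our first lemma is the basic consequence of embeddedness.

\begin{lem}\label{sign}
Suppose a branch of $\ph$ maps a disk in $\Sigma_n$ conformally onto $D_{\Lambda_n}(a_n)$, where $\Lambda_n\to\infty$. Suppose that, for some $\kappa_n>0$, the functions $\kappa_n^{-1}\psi(a_n+\Lambda_ns)$ converge locally uniformly on $D_1(0)$ to a function $f$ without zeros. Then $\re f$ does not take both signs.
\end{lem}

\begin{proof}
Otherwise $\re f$ vanishes at some $s_0$ and takes both signs in every neighborhood of $s_0$. We may assume that $\im(a_n+\Lambda_ns_0)/\Lambda_n$ has a limit in $[-\infty,\infty]$.

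Suppose the limit is zero. Center $\ph$ at $\re(a_n+\Lambda_ns_0)$ and rescale $\Sigma_n$ by $\kappa_n^{-1}$. The immersions converge on $\C$ to one with $dh=f(s_0)\,d\ph$. Since $f(s_0)$ is imaginary, this is the universal cover of a catenoid, and it has period $2\pi$. So over any compact set, the sheet at $\ph+2\pi$ is a normal graph over the sheet at $\ph$. The graphing functions tend to zero and have no zeros. By the Harnack inequality they converge, after normalization, to a positive Jacobi function. This is impossible, as a complete stable minimal surface is flat \cite{FS}.

Suppose the limit is not zero, say positive. After shrinking the disk around $s_0$, we may assume that $y\ge\Lambda_n$ on it and that the convergence is uniform. Let $\ph_0$ be its lowest point. We have $\psi'/\psi=O(1/\Lambda_n)$. Integrating \eqref{W} by parts along a segment gives, on $D_{\Lambda_n/2}(a_n)$,
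\[
2(\bar w(\ph)-\bar w(\ph_0))=e^{-i\ph}\psi(\ph)(1+o(1)).
\]
Hence $d\log(\bar w-\bar w(\ph_0))=-i\,d\ph+o(1)|d\ph|$. So each $\ph\in D_{\Lambda_n/4}(a_n)$ has a partner $\ph'=\ph+2\pi+o(1)$, depending continuously on $\ph$, with $w(\ph')=w(\ph)$. Now
\[
x_3(\ph')-x_3(\ph)=\kappa_n(2\pi\re f+o(1))
\]
takes both signs. It therefore vanishes somewhere, contradicting embeddedness.
\end{proof}

\begin{lem}\label{diam}
A connected compact minimal surface with at most $N$ boundary curves, of total length $L$, has diameter at most $C(N)L$ and area at most $C(N)L^2$.
\end{lem}

\begin{proof}
Let $d$ be the diameter. The first variation formula bounds the area by $dL/2$. The distance from a fixed point of the surface takes all values in $[0,d/2]$. On the boundary it takes values in $N$ intervals of total length at most $L$. So if $L\le d/4$, some point has distance at least $d/(8N+8)$ from the boundary. The monotonicity formula then gives $\pi d^2/(8N+8)^2\le dL/2$.
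\end{proof}

\subsection{The large scale structure}
On the compactification of $\Sigma_n$, mark $\infty$ and the zeros of $dh$ and $d\ph$. These marked curves converge in the sense of Deligne and Mumford. Thus they consist of thick parts, which converge to the components $S$ of a nodal curve, and of annuli $\{\rho_n/\delta<|\zeta|<\delta\}$ with $\rho_n\to0$, one for each node. We use the standard description of limits of differentials with prescribed zeros and poles \cite{BCGGM1,BCGGM2}:
\begin{enumerate}
\item[(a)] For each $S$ there are $\alpha_n,\beta_n>0$ so that $dh/\alpha_n\to\eta$ and $d\ph/\beta_n\to\omega$ away from the nodes and marked points. Here $\eta,\omega$ are non-zero meromorphic forms on the normalization of $S$. Their zeros and poles lie at nodes and marked points, and at marked points they have the same orders as $dh$ and $d\ph$.
\item[(b)] On each annulus, each of $dh$ and $d\ph$ has the form $b_n\zeta^ke^{f_n}d\zeta/\zeta$, with $b_n\in\C$, $k\in\Z$ and $|f_n|\le C(|\zeta|+\rho_n/|\zeta|)$.
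\end{enumerate}
For $d\ph$, call $|b_n\zeta^k|$ the \emph{size}. It is monotone along the annulus, and at each end it is comparable to the $\beta_n$ of the adjacent component. We treat a punctured disk about $\infty$ as one more annulus. On it the size tends to infinity at the puncture.

For each $S$ we may assume that $\beta_n\to\infty$, $\beta_n=1$ or $\beta_n\to0$. In the first case we call $S$ \emph{large}, and we regard the puncture as large too. If an annulus joins something large to a component with $\beta_n\to0$, we mark a point of size one on it. This inserts a sphere with $\beta_n=1$.

An annulus joining something large to a component $S$ with $\beta_n=1$ is called a \emph{hole}. The holes at $S$ correspond exactly to the poles of $\omega$ of order at least two. For each hole, cut $\Sigma_n$ along a small circle $\gamma\subset S$ about this pole. Let $U_n$ be the union of the pieces that contain the large thick parts and the end.

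\begin{lem}\label{large}
If the circles are small enough, then $U_n$ is connected and $\Phi=x_3+iy$ embeds it in $\C$. By taking the circles small and then $n$ large, one can make $\sup_{U_n}|E|$ arbitrarily small. At each hole one may take $\alpha_n=1$, the pole of $\omega$ is double, and $\eta/\omega=1$ there. The curves $\Phi(\gamma)$ of distinct holes move infinitely far apart.
\end{lem}

\begin{proof}
On a large component, $\eta/\omega$ is constant. Otherwise its real part would change sign near a point that is neither a node nor marked, contrary to Lemma \ref{sign}. In particular, $G$ has no zeros or poles in $U_n$. Next consider an annulus with a large end. It contains circles, increasingly far from both ends, on which the size tends to infinity. Near them $\psi$ is a constant multiple of $\zeta^m(1+o(1))$, and Lemma \ref{sign} forces $m=0$. By the maximum principle, on each component of $U_n$ the function $\psi$ is a constant times a function close to $1$.

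A component of $U_n$ not containing the end would be compact, so the harmonic function $y$ would attain its maximum on some $\gamma$. But near $\gamma$, up to a constant, $y$ converges to $\im\int\omega$, which is unbounded above near the pole. So $U_n$ is connected. Since $\psi(\infty)=1$, the claims about $E$, $\alpha_n$ and $\eta/\omega$ follow.

The Jacobian of $\Phi$ with respect to $\ph$ is $\re\psi>0$, and $\Phi=\ph+o(1)$ at the end. Consider a hole at which the pole has order $k+1$. There $\Phi$ converges, up to a constant, to $\re\int\eta+i\im\int\omega$. So $\Phi(\gamma)$ is $C^1$ close to a round circle traversed $k$ times, whose radius becomes large as $\gamma$ shrinks. Its winding number about every point is non-negative, and it is $k$ near the center. The number of preimages in $U_n$ of a generic point is $1$ minus the sum of these winding numbers. As this number is non-negative, $k=1$, $\Phi$ is injective, and no two of the circles enclose a common point. The circles can be made arbitrarily large, so their centers move infinitely far apart.
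\end{proof}

Since $\Phi$ has bounded oscillation on compact subsets of such an $S$, each component carries at most one hole. Hence all other poles of $\omega$ on $S$ are simple. We call a hole \emph{axial} if $y$ stays bounded on $\gamma$, and \emph{remote} if $|y|\to\infty$ there.

\subsection{Remote holes}

\begin{lem}\label{remote}
At a remote hole, $S$ is a sphere and $\eta=\omega$. This form has no zeros or poles other than the double pole.
\end{lem}

\begin{proof}
Assume $y\to+\infty$, and call the double pole $P$. Fix a base point in $S$ and let $\lambda_n\to0$ be the value of $|G|$ there. Then $G/\lambda_n$ converges to a function $\hat G$, meromorphic on $S\setminus\{P\}$. After subtracting constants, $(2\lambda_n\bar w,x_3)$ converges away from the nodes and marked points to a map $(W,v)$ with
\[
dW=-i\eta/\hat G,\qquad dv=\re\eta .
\]
So $W$ is meromorphic on $S\setminus\{P\}$. In a coordinate $z$ with $z(P)=\infty$ we have $\hat G=z^\nu e^{iz}(1+O(1/z))$, for an integer $\nu$, and $\eta=(1+O(1/z))dz$. Integrate from $-i\infty$, using that $W$ is single valued. After adjusting $W$ by a constant, we get
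\[
W=\hat G^{-1}(1+O(1/z)).
\]

Let $V$ be $\C\setminus\{0\}$ minus the finitely many critical values of $W$ and its values at nodes and marked points. The point $P$ is at infinite distance in the metric $|dW/W|$. Hence $W^{-1}(V)\to V$ is a covering, and it is connected. Each fiber consists of finitely many points and two sequences tending to $P$. Along one sequence $v$ increases, and along the other it decreases, in steps tending to $2\pi$. So the heights $v$ on a fiber are discrete and unbounded in both directions, and those of large modulus are attained only once.

Over a disk in $V$, the difference of the heights of two sheets is harmonic. It cannot change sign, because $\Sigma_n$ is embedded. So it vanishes either nowhere or identically. The second case is impossible, as we could continue analytically until one of the two sheets is very high. Thus each fiber is ordered like $\Z$, and the monodromy acts by translations. A small loop about a point of $\C\setminus\{0\}$ fixes the high sheets, so it acts trivially. It follows that our covering is a restriction of the exponential covering. Therefore $\log W$ is single valued and injective, and it extends to a biholomorphism $S\setminus\{P\}\to\C$.

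Near a node other than $P$, the function $v$ is trapped between the heights of two regular sheets, so it extends harmonically. Hence $\eta$ is holomorphic away from $P$, and $\eta=i\,dW/W$. Then $\hat G=1/W$ and $\omega=\eta$.
\end{proof}

In particular, $d\ph$ has no period around a remote hole. The same is true at an axial hole. To see this, take two lines $\re\Phi=t$ that miss all the curves $\Phi(\gamma)$ and enclose this axial hole and no other axial hole. Each corresponds to an embedded plane curve in $\Sigma_n\cap\{x_3=t\}$. By \eqref{W} its unit tangent is $e^{i\theta}$, which tends to $e^{it}$ at both ends. By the theorem of turning tangents, $\int d\theta=0$ along it. So the periods of $d\ph$ around the enclosed holes add up to zero, as required.

Thus $\ph$ is single valued on $U_n$. The count in the proof of Lemma \ref{large} shows that it is injective and that the holes move apart in the $\ph$-plane. By Lemma \ref{remote}, $\ph$ extends injectively over each remote hole, apart from small neighborhoods of the other nodes of $S$.

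To summarize, there are real numbers $t_n^j$, with diverging differences, and points $\zeta_n^k$, with $|\im\zeta_n^k|\to\infty$, which have the following properties. We call the $\zeta_n^k$ \emph{mouths}; they stay a definite distance apart. For large $R$, small $\ep>0$, and then large $n$, the function $\ph$ identifies a domain in $\Sigma_n$ with
\[
\Omega_n=\C\setminus\Big(\bigcup_jD_R(t_n^j)\cup\bigcup_kD_\ep(\zeta_n^k)\Big).
\]
On $\Omega_n$ we have $|E|\le\frac12$, and $E\to0$ on each $\partial D_\ep(\zeta^k_n)$. The components of $\Sigma_n\setminus\Omega_n$ have compact closures, which we call \emph{blocks}.

If a block is a disk, then $dh$ has no zeros in it, by the argument principle. So $\ph$ extends holomorphically and maps the block conformally onto the omitted disk. We add all such blocks to $\Omega_n$, and assume from now on that no block is a disk.

Fix $R$ and $\ep$ so that the above also holds for $R/2$ and $\ep/2$. Let
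\[
c_n=\max_k\ \max_{\partial D_{\ep/2}(\zeta_n^k)}|E|,
\]
with $c_n=0$ if there are no mouths. Then $c_n\to0$. By Cauchy's formula, $E$ is a sum of principal parts, one for each omitted disk. Therefore, on $\Omega_n$,
\begin{equation}\label{m}
|E|\le m:=C\sum_j|\ph-t_n^j|^{-\lambda}+Cc_n\sum_k|\ph-\zeta_n^k|^{-1}.
\end{equation}
Here $\lambda=1$, and we may take $\lambda=2$ once we know that $\oint dh=0$ around each $\partial D_R(t_n^j)$. In either case,
\begin{equation}\label{pos}
|\xi|\le C+Cme^{|y|}\quad\text{on }\Omega_n .
\end{equation}
Indeed, on the line $y=2R$ both $\sup|E|$ and $\int|E'|$ are bounded. So integration by parts in \eqref{xi}, starting from $\theta=-\infty$, bounds $\xi$ on that line. Any point $\ph$ is reached from the line by a vertical segment followed by a path of bounded length, both in $\Omega_n$. Since $m(\ph')\le C(1+|\ph-\ph'|)^2m(\ph)$ on $\Omega_n$, integration along this route gives \eqref{pos}.

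Let $w_n^k$ be the value of $e^{i\theta}\sinh y$ at $\zeta_n^k$.

\begin{lem}\label{blocks}
A block is bounded either by a single circle $\partial D_R(t_n^j)$ or only by circles about mouths. In the second case, if $\ep$ is small, $w_n^k/w_n^{k'}\to1$ for any two of its mouths, the block lies over the disk $|w-w_n^k|<|w_n^k|/10$, and $x_3$ has bounded oscillation on it.
\end{lem}

\begin{proof}
The axial circles have bounded length and stay at bounded distance from the axis, and their heights move apart. By Lemma \ref{diam}, a block with only axial circles has exactly one.

The circle about $\zeta_n^k$ has length at most $C\ep|w_n^k|$, with $C$ independent of $\ep$. On it $w=e^{i\theta}\sinh y\,(1+o(1))$, by \eqref{pos}. Given a block with mouths, choose the one with $|w_n^k|$ largest. By Lemma \ref{diam} the block has diameter at most $C\ep|w_n^k|$. So for small $\ep$ it lies over the stated disk and has no axial circle. As $\ep$ may be decreased at will, the ratios tend to $1$.

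All but a bounded number of the disks $D_1(\zeta_n^k+2\pi q)$, $q\in\Z$, lie in $\Omega_n$. Each of these contains a graph over $\{|w-w_n^k|<|w_n^k|/10\}$, on which $x_3$ has bounded oscillation. Since $|E|\le\frac12$, the heights of these graphs have bounded gaps and are unbounded in both directions. The block is trapped between two consecutive ones.
\end{proof}

Each axial circle thus bounds a compact surface, and from now on $\lambda=2$ in \eqref{m}.

\subsection{Absence of necks}

\begin{prop}\label{nonecks}
There are no mouths.
\end{prop}

\begin{proof}
Suppose there are. The circle about a mouth projects injectively onto a convex plane curve. By Rad\'o's theorem, which holds for surfaces of any topology \cite{Me}, a block bounded by this circle alone would be a disk. So every block with a mouth has at least two. Let $\zeta_n^0$ be a mouth at which $c_n$ is attained, and put $\Lambda=|\im\zeta_n^0|$ and $r=e^\Lambda$.

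\medskip\noindent\emph{Step 1: $\liminf c_n\Lambda>0$.}
Suppose $c_n\Lambda\to0$, and let $B$ be the block of $\zeta_n^0$. The axial principal parts of $E$ have primitives of order $|\ph-t_n^j|^{-1}$, and the other principal parts are $O(c_n)$. So between points $\ph,\ph'\in\Omega_n$ with $|y|\ge\Lambda/2$, the function $x_3-\theta$ changes by $o(1)(1+|\ph-\ph'|/\Lambda)$. By Lemma \ref{blocks}, the real parts of two mouths of $B$ differ by a non-zero multiple of $\pi$, up to $o(1)$. So between the heights of the boundary curves of $B$ there is a gap of length $2$. It contains an interval of length $\delta=2/(2g+1)$ with no critical value of $x_3$.

Over this interval $B$ contains an annulus foliated by closed horizontal curves. In the metric $|dh|$ it is a flat cylinder of height $\delta$ and of some circumference $\ell$. Since $\ell$ is a vertical flux, it is at most the sum of the numbers $|\oint dh|=|\oint E\,d\ph|$ over the curves of $\partial B$. Hence $\ell\le Cc_n$.

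The horizontal curves are embedded, so $\oint d\theta=\pm2\pi$ on them. The mean of $y$ over these curves is therefore an affine function of $x_3$ with slope $\pm2\pi/\ell$. Its modulus is at least $\pi\delta/(2\ell)$ on a quarter of the interval. By Jensen's inequality and Lemma \ref{diam},
\[
\tfrac{1}{16}\delta\ell\,e^{\pi\delta/\ell}\le\operatorname{Area}(B)\le Ce^{2\Lambda}.
\]
Thus $1/\ell\le C\Lambda$, a contradiction.

\medskip\noindent\emph{Step 2: A harmonic limit.}
Call a mouth \emph{near} if its values of $x_3$ and $|y|$ stay at bounded distance from those of $\zeta_n^0$. By Lemma \ref{blocks}, a block with a near mouth has only near mouths. The near mouths with $y>0$ stay at bounded distance from each other in the $\ph$-plane, and they move away from all other mouths. Center the plane at one of them, so that they converge to a finite set $Z$. By Step 1, $\Lambda^{-2}=o(c_n)$. So $m/c_n$ is locally bounded on $\Omega_n$, and its limit is $O(1/|\ph|)$ at infinity.

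The functions $E/c_n$ are holomorphic on compact subsets of $\C\setminus Z$, are bounded on an open set, and take each value at most $4g$ times. By Montel's theorem on quasi-normal families \cite{Sch}, they converge off a finite set to a finite limit. By the maximum principle, they converge locally uniformly on all of $\C\setminus Z$, say to $E_+$.

Define $p$ by $2\bar w=e^{-i\ph}(1+p)$. By \eqref{pos} and \eqref{W},
\[
|p|\le C(m+r^{-1})\ \text{ on }\Omega_n,\qquad \partial_\ph p=i(p-E),\qquad \partial_{\bar\ph}p=O(r^{-2}).
\]
As $r^{-1}=o(c_n)$, the functions $p/c_n$ converge on $\C\setminus Z$ to a holomorphic $f$ with $f'=i(f-E_+)$ and $f=O(1/|\ph|)$. Now put
\[
\tau=x_3-\arg w=x_3-\theta+\im\log(1+p).
\]
Then $2\partial_\ph\tau=p\psi/(1+p)+O(r^{-2})$. So, up to constants, $\tau/c_n$ converges in $C^1$ to a harmonic function $\tau_+$ with $2\partial_\ph\tau_+=f$. If $\tau_+$ is constant, then $E_+=0$.

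Treat the near mouths with $y<0$ in the same way. On either family of sheets, $s=\log w$ becomes in the limit an affine function of $\ph$ or $\bar\ph$. We have therefore obtained harmonic functions $\tau_\pm(s)$, with one singular point $s_k$ for each near mouth, whose gradients are $O(1/|s|)$ at infinity. By the choice of $\zeta_n^0$, they are not both constant.

\medskip\noindent\emph{Step 3: The singularities are logarithmic.}
Let $B$ be a block with near mouths, and fix a branch of $\arg w$ on it. Subtract a constant so that $\tau$ is bounded on $B$. Since $x_3$ is harmonic and has bounded oscillation, $\int_B|\nabla x_3|^2\le C$. If $F(w)$ is harmonic, then on a minimal surface $|\Delta F|\le|D^2F|\,|\nabla x_3|^2$. Hence
\begin{equation}\label{lap}
\int_B|\Delta\tau|\le Cr^{-2},\qquad \int_B|\Delta(1/w)|\le Cr^{-3}.
\end{equation}
Also $\int_{\partial B}|\nabla\tau|\le Cc_n$. Integrating by parts against a truncation of $\tau$ gives, for all $a<b$,
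\[
\int_{B\cap\{a<\tau<b\}}|\nabla\tau|^2\le Cc_n(b-a).
\]
So on a punctured disk about $s_k$, the Dirichlet integral of $\tau_\pm$ over $\{a<\tau_\pm<b\}$ is at most $C(b-a)$. Thus a holomorphic function with real part $\tau_\pm$ can map a subdomain univalently onto a disk only if that disk has radius at most $C$. By Bloch's theorem, $|\nabla\tau_\pm|\le C/|s-s_k|$. Together with the decay at infinity, this gives
\[
\tau_\pm=\sum Q_k\log|s-s_k|+\mathrm{const}.
\]
The sum is over the near mouths of the corresponding sign. The $Q_k$ are real and not all zero.

\medskip\noindent\emph{Step 4: Balancing.}
Near each curve of $\partial B$, the surface is the graph of $u=\arg w+\tau$, with gradient $O(1/r)$. Let $\nu$ be the outer normal of the projected curve. The horizontal flux through the curve is
\[
\oint\Big(\sqrt{1+|Du|^2}\,\nu-\frac{(Du\cdot\nu)\,Du}{\sqrt{1+|Du|^2}}\Big)
=\overline{2i\oint u_w^2\,dw}+O(r^{-3}).
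\]
These fluxes add up to zero. Since $u_w=1/(2iw)+\tau_w$,
\[
\sum\oint\tau_w^2\,dw-i\sum\oint\tau_w\frac{dw}{w}=O(r^{-3}),
\]
where the sums are over the curves of $\partial B$. The second sum is itself $O(r^{-3})$. Indeed, in the flat metric,
\[
\oint\big(w^{-1}\partial_\nu\tau-\tau\,\partial_\nu w^{-1}\big)=-2i\oint\tau_w\frac{dw}{w}.
\]
Passing to the induced metric changes the left side by $O(r^{-3})$, and then Green's formula on $B$ and \eqref{lap} apply.

So $\sum\oint\tau_s^2\,ds/w=O(r^{-3})$. Multiply by $w_n^k/c_n^2$, for a mouth $k$ of $B$, and let $n\to\infty$. By Lemma \ref{blocks} and Step 1,
\[
0=\sum_{k\in B}\Res_{s_k}e^{s_k-s}(2\partial_s\tau_\pm)^2
=\sum_{k\in B}\Big(-Q_k^2+2\sum_{k'\ne k}\frac{Q_kQ_{k'}}{s_k-s_{k'}}\Big).
\]
Here $k'$ runs over the near mouths with the same sign of $y$ as $k$. Now add these equations over all blocks with near mouths. The double sums cancel by antisymmetry, and we are left with $\sum Q_k^2=0$. This is a contradiction.
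\end{proof}

\section{Proof of Theorem \ref{main}}

By Proposition \ref{nonecks}, $\Omega_n=\C\setminus\bigcup_{j=1}^lD_R(t_n^j)$. The $j$-th circle bounds a block $B_n^j$ of genus $g_j\ge1$, and $\sum g_j=g$ because $\Omega_n$ is planar. The blocks have bounded diameter and area.

\begin{proof}[Proof of Theorem \ref{main}]
Put $d(\ph)=\min_j|\ph-t_n^j|$. We claim that on $\Omega_n$
\begin{equation}\label{final}
|E|\le Cd^{-2},\qquad |x_3-\theta|\le Cd^{-1},\qquad |\xi|\le Cd^{-2}\cosh y .
\end{equation}
The first estimate is \eqref{m}, and the second follows by integrating the principal parts. The holomorphic forms $G^{\pm1}dh$ have no periods around the blocks. So $e^{\pm i\ph}E\,d\ph$ has a single valued primitive on $\Omega_n$. Integrating from $\pm i\infty$, we find one that is $O(d^{-2}e^{\mp y})$. The third estimate now follows from \eqref{xi}; the constant of integration vanishes by Theorem \ref{endthm}.

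Apply $\sigma_{-t_n^j}$, which subtracts $t_n^j$ from $\ph$. By \eqref{final}, the immersions converge smoothly on $\{|\ph|>R\}$ to a proper immersion $X$ that satisfies the same estimates with $d=|\ph|$. Moreover, only $B_n^j$ and a bounded part of the $\ph$-plane meet a given ball. So area and genus are locally bounded. By \cite[Theorem 1.1]{Wh}, the surfaces converge to a smooth, properly embedded minimal surface $\Sigma^j$. On each component of $\Sigma^j$, the convergence is either smooth with multiplicity one or has higher multiplicity.

The surface $\Sigma^j$ is connected, since a component missing the image of $X$ would be compact. By \eqref{final}, only one sheet passes near $X(\theta)$ for large real $\theta$. So the convergence is smooth with multiplicity one. It follows that $\Sigma^j$ has genus $g_j$ and one end, and \eqref{final} shows that $\Sigma^j\in\cH(g_j)$. This proves (1) and (2). Item (3) is immediate from \eqref{final}.

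For (4), we have $\dist(\cdot,H)\le C/d$ on $\Omega_n$. Where $|y|\le1$ this is clear from \eqref{final}. Where $|y|\ge1$ and $d$ is large, \eqref{final} gives $x_3-\arg w=O(1/d)$ modulo $\pi$. Also, the point with parameter $\ph$ lies within $Ce^{d(\ph)}$ of some $(0,0,t_n^j)$. This proves (4).

Finally, $|A|^2\le8$ on $\Omega_n$, and $|A|$ is bounded on the blocks by (1). So every sequence in $\cH(g)$ has a sub-sequence with bounded curvature. Hence $C(g)$ exists.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cpt}]
The first claim follows from (1) and (3). For the second, let $\lambda_n$ be the pitch, and move $\Sigma_n$ into $\cH(g)$ by a similarity. Let $p_n$ be the image of the origin. A shortest geodesic loop $\gamma_n$ at $p_n$ is simple and non-contractible, and has length at most $2\Delta/\lambda_n$. On it $\inj\ge\epsilon/\lambda_n$. As a space curve it has total curvature at least $\pi$, so its length is at least $\pi/C(g)$. Thus $\lambda_n\le C$.

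Suppose $\gamma_n$ lies in $\{d>R'\}\subset\Omega_n$. Then it encloses some $D_{R'}(t_n^j)$, and so it bounds a compact domain in $\Sigma_n$ with absolute total curvature at least $(R'-R)/C$. By the Gauss--Bonnet theorem this is at most $4\pi g+\pi$, so $R'$ is bounded. Hence $\gamma_n$ passes within bounded intrinsic distance of some $B_n^j$, where the injectivity radius is bounded above. So $\lambda_n\ge1/C$, and $p_n$ is at bounded distance from $B_n^j$. Now apply (1).
\end{proof}

\section{Proof of Theorem \ref{balance}}

\begin{proof}
Write $E=\sum_kE_k$, where $E_k$ is the principal part at $D_R(t_n^k)$. Then
\[
E_k=\mu_n^k(\ph-t_n^k)^{-2}+O(|\ph-t_n^k|^{-3}),\qquad \mu_n^k\to\mu^k,
\]
and $\mu(\Sigma_n)=\sum_k\mu_n^k$. This proves the first claim.

Let $F=\int G\,dh$ and $\tilde F=\int G^{-1}dh$, which are single valued on $\Omega_n$. Up to constants, $2w=i(\overline{\tilde F}-F)$, and the conjugate surface has $2w^*=-(\overline{\tilde F}+F)$. The torque about the $x_3$-axis through $\partial B_n^j$ is
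\[
\im\oint\bar w\,dw^*=\tfrac12\re\oint\tilde F\,dF .
\]
It vanishes, since this curve bounds.

As in the proof of \eqref{final}, the function $P_k=e^{i\ph}\int_{-i\infty}^\ph e^{-i\ph'}E_k\,d\ph'$ is holomorphic outside $D_R(t_n^k)$ and is $O(|\ph-t_n^k|^{-2})$. From $P_k'-iP_k=E_k$ we get
\[
P_k=i\mu_n^k(\ph-t_n^k)^{-2}+O(|\ph-t_n^k|^{-3}).
\]
We may take $\tilde F=e^{-i\ph}(i+\sum P_k)$, so that $\tilde F\,dF=(i+\sum P_k)(1+\sum E_k)\,d\ph$. Integrate around $t_n^j$. Terms that do not involve the index $j$ are holomorphic inside the circle. Terms that involve only $j$ have no residue at infinity. Expanding the remaining terms about $t_n^j$,
\[
\oint\tilde F\,dF=\sum_{k\ne j}\oint(P_jE_k+E_jP_k)\,d\ph
=8\pi\sum_{k\ne j}\frac{\mu_n^j\mu_n^k}{(t_n^j-t_n^k)^3}+O\big((\delta_n^j)^{-4}\big).
\]
Take real parts and multiply by $(\delta_n^j)^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noloss}]
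(1) If $l\ge2$, then the annulus $R<|\ph-t_n^1|<(t_n^2-t_n^1)/2$ has modulus tending to infinity and has positive genus on both sides. So the conformal structures degenerate.

(2) After a screw motion, the line lies in $\{x_3=0\}$. If $|t_n^j|\to\infty$, then $B_n^j$ is disjoint from its image and so embeds in the quotient. This is impossible, so all the $t_n^j$ are bounded.

(3) Suppose $l=2$. Then $\re(\mu^1\mu^2)=0$, and each $\Sigma^j\in\cH(1)$ contains the axis. By reflection in the axis, the Laurent coefficients of $E$ on $\Sigma^j$ are real. So it suffices to show that $\mu^j\ne0$.

By \cite[Theorem 0.1]{BBs}, $\Sigma^j$ is invariant under a half-turn that preserves its orientation. This half-turn preserves $H$, so it is about a horizontal line meeting the axis. Its composition with the half-turn about the axis is a half-turn about another horizontal line. The composition fixes a point of $\Sigma^j$ and reverses orientation, so that line lies in $\Sigma^j$. By \cite[Theorem 2.5]{HW2}, $\Sigma^j\cap H$ consists of this line and the axis.

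If $\mu^j=0$, then $x_3-\theta=a\re\ph^{-k}+O(|\ph|^{-k-1})$ with $a\ne0$ and $k\ge2$. As in \eqref{final}, the same expansion holds for $x_3-\arg w$ near the ray $\arg\ph=\pi/(2k)$. So this function changes sign there. This gives points of $\Sigma^j\cap H$ with both $|w|$ and $x_3$ large, a contradiction.

(4) If $l\ge2$, all the numbers $\re(\mu^l\mu^k)$ are positive. For $j=l$, every term in Theorem \ref{balance} is then positive, and the term $k=l-1$ does not depend on $n$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{example}}

We attach a small neck to the helicoid at distance $e^\Lambda/2$ from the axis. The force found in Step 4 above is cancelled by a pole of $dh$ placed outside the region that we keep.

\subsection{The data}
Fix $K\ge3$, put $J=\int_0^\infty e^{-u}(u+2K)^{-1}du$, and let $\Lambda\to\infty$. Constants may depend on $K$. We use real parameters
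\[
c\in[1/\Lambda,2/\Lambda],\qquad b\in[-1,0],\qquad s\in[-2/J,1/J],
\]
and set
\[
z_0=\tfrac\pi2+cb+i\Lambda,\qquad a=z_0+2iK,\qquad q=\frac{z-z_0}{z+z_0}.
\]
For $p\in D_{c/2}(z_0-c)$ put $q_*=e^{iz_0}q(p)$. Let $T$ be the torus $\C^*/(q\sim q_*^2q)$, with fundamental annulus $|q_*|\le|q|\le|q_*|^{-1}$.

For a form $\alpha$ on the $z$-sphere that is regular at $\pm z_0$, let $\mathcal P\alpha$ be the sum of its pull-backs under $q\mapsto q_*^{2k}q$, $k\in\Z$. Write $\omega_u=dz/(z-u)-dz/(z+u)$, so that $\omega_{z_0}=dq/q$. Define
\[
dh=c\,\omega_{z_0}+\mathcal P(dz+cs\,\omega_a),\qquad
\frac{dG}G=-\omega_{z_0}+\mathcal P(i\,dz+\omega_p),\qquad G|_{z=0}=1 .
\]
Over the loop $\Gamma=\{|q|=|q_*|\}$ the series have no periods. Over a path from $q$ to $q_*^2q$, the period of $\mathcal P\alpha$ telescopes to $\int_{-z_0}^{z_0}\alpha$. So the choice of $q_*$ makes $G$ single valued.

On the fundamental annulus, the terms with $k\ne0$ contribute $O(e^{-2\Lambda/3})|dq/q|$. Up to this error, and up to a factor $1+O(e^{-\Lambda/2})$ in $G$,
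\begin{equation}\label{data}
dh=dz+c\,\omega_{z_0}+cs\,\omega_a,\qquad
G=e^{iz}\frac{(z-p)(z+z_0)}{(z+p)(z-z_0)} .
\end{equation}
By Rouch\'e's theorem there is a unique $p$, depending continuously on the parameters, at which $dh$ vanishes. It satisfies $z_0-p=c+O(c^2)$.

Let $D\subset T$ be the region $|\im z|\le\Lambda+K$, $|\re z|\le e^{\Lambda+K}$. It is a torus minus a disk. In $D$ the zeros of $dh$ are $\pm p$, which are the zero and the pole of $G$. So \eqref{W} defines a possibly multi-valued minimal immersion $X=(w,x_3)$ of $D$, with $X(0)=0$.

\subsection{The periods}
The involution $z\mapsto-z$ takes $(G,dh)$ to $(1/G,-dh)$ and $(w,x_3)$ to $(-\bar w,-x_3)$. It acts as $-1$ on $H_1(D)$ and fixes $q_*$. Also $\re\oint_\Gamma dh=0$. Hence $X$ is single valued provided
\begin{equation}\label{periods}
x_3(q_*)=0,\qquad \im\oint_\Gamma G\,dh=0,\qquad \re w(q_*)=0 .
\end{equation}
We evaluate $X(q_*)$ along a path from $z=0$ that approaches $z_0$ vertically from below.

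Since $\log|q_*|=-\Lambda+O(\log\Lambda)$,
\[
x_3(q_*)=\tfrac\pi2-c\Lambda+o(1).
\]
For the other two conditions, write $v=z-z_0$ and $d=z_0-p$. Write the form in \eqref{data} as $dh=(c/v+h_1(v))\,dv$. Then $h_1=1+cs/(z-a)+O(c^2)$ near $z_0$ and along the path, and $c=d\,h_1(-d)$ up to an exponentially small error. Integrating over $|v|=1$ and taking the residue at $v=0$,
\begin{align*}
\oint_\Gamma G\,dh&=4\pi i\,c\,e^{iz_0}\big(1+\tfrac{ic}2+O(c^2)\big)\\
&=-4\pi c\,e^{-\Lambda}\big(1+ic(b+\tfrac12)+O(c^2)\big).
\end{align*}
Next, $(c+vh_1(v))/(v+d)=h_1(v)+O(c^2)$. So along the path
\[
G^{-1}dh=e^{-iz}\Big(1+\frac{cs}{z-a}+O(c^2)\Big)dz,
\]
while $\int G\,dh=O(1)$. Therefore
\[
2\bar w(q_*)=e^{-iz_0}\big(1+icsJ+O(c^2)\big)=-ie^\Lambda\big(1+ic(sJ-b)+O(c^2)\big).
\]
After division by non-zero factors, the three quantities in \eqref{periods} are thus
\[
\tfrac\pi2-c\Lambda+o(1),\qquad b+\tfrac12+o(1),\qquad sJ-b+o(1).
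\]
By the Poincar\'e--Miranda theorem they have a common zero in the parameter box. We fix such a zero. Note that $c\Lambda\to\pi/2$.

\subsection{Embeddedness}
Let $N_\delta\subset D$ be the annulus where $z$ is within $\delta$ of $\pm z_0$, for a fixed $\delta\le1/10$. Outside $N_\delta$ we have $G=e^{iz}(1+O(c))$ and $dh=(1+O(c))dz$. Integrating as for \eqref{pos}, with $z=x+iy$,
\begin{equation}\label{out}
w=e^{ix}\sinh y+O(c\cosh y),\qquad x_3=x+O(c\log\Lambda).
\end{equation}
So two such points with the same image are at distance $o(1)$. On small disks, after $w$ is divided by the value of $\cosh y$ at the center, $X$ is $C^1$ close to an embedding. Hence $X$ is injective outside $N_\delta$.

Let $v_*$ be the value of $v$ at $q_*$, so that $|v_*|=ce^{-\Lambda}(1+o(1))$. In the coordinate $v/v_*$ we have $G\to-v_*/v$ and $dh/c\to dv/v$. So $c^{-1}(X-X(q_*))$ converges smoothly to a catenoid on compact subsets of $\C^*$.

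On $|v_*|\le|v|\le\delta$ we have
\[
x_3=c\log|v/v_*|+\re v+O(c|v|)+o(c).
\]
Where $|v|\ge10|v_*|$, this is positive. There, too, $2\,d\bar w$ differs from $-ie^{-iz_0}dv$ by a relative error less than $1/4$. So this part of $N_\delta$ is a graph lying in $\{x_3>0\}$, and its image under the involution is a graph lying in $\{x_3<0\}$. The remaining part of $N_\delta$ is embedded and meets these graphs only along its boundary. For $|v|\le100|v_*|$ this follows from the convergence to the catenoid, and beyond that from comparing heights. Thus $X$ is injective on $N_\delta$.

Finally, on $N_{1/100}$ we have $|x_3|\le\frac\pi2+\frac1{50}$ and $|\log(w/w(q_*))|\le\frac1{50}$. By \eqref{out}, any point with the same image as a point of $N_{1/100}$ lies in $N_{1/10}$. So $X$ is an embedding.

\subsection{Conclusion}
Choose $R$ close to $e^{\Lambda+K}/4$ so that $\partial B_R(X(q_*))$ is transverse to $X(D)$. By \eqref{out}, $X(\partial D)$ lies outside this ball. Let $\Sigma$ be the component of $X(D)\cap\overline{B_R}(X(q_*))$ through $X(q_*)$. The loop $\Gamma$ and the symmetric loop through $z=0$ and $q_*$ lie within $2e^\Lambda$ of $X(q_*)$. So $\Sigma$ has genus one and $r_+(\Sigma)\le2e^\Lambda$.

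Since $\Sigma$ carries all the genus of $D$, each curve of $\partial\Sigma$ cuts off its own component of $X(D)\setminus\Sigma$. By the convex hull property, each such component contains $X(\partial D)$. So $\partial\Sigma$ is connected.

Now take $K=n\ge3$, translate $X(q_*)$ to the origin, and rescale by $1/c$. Choose $\Lambda=\Lambda_n$ so large that the intrinsic ball of radius $n$ about the origin is within $1/n$, in $C^n$, of the catenoid. The resulting surfaces lie in $\cE(1,1,R_n)$, satisfy \eqref{inj} with constants independent of $n$, and have $R_n/r_+\ge e^n/9$. This proves Theorem \ref{example}. \qed

\end{document}
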